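\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Conj}[Thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cor}{\operatorname{cor}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\kk}{\mathbf{k}}
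\newcommand{\m}{\mathbf{m}}
\newcommand{\w}{\mathbf{w}}
\renewcommand{\bar}{\overline}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[The ordinary weight conjecture in class two]{The ordinary weight conjecture for blocks with defect groups of class two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p\geq 5$, we prove Robinson's ordinary weight conjecture and Dade's projective conjecture for all $p$-blocks of finite groups whose defect groups have nilpotency class at most two. More generally, both conjectures hold if a Sylow $p$-subgroup of $\Sp_4(p)$ is not involved in the defect group, and they hold for all blocks of a finite group if it is not involved in any composition factor. The proof uses the recent solution of Alperin's weight conjecture and the classification of finite simple groups.
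\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group, let $p$ be a prime, and let $B$ be a $p$-block of $G$ with defect group $D$. The fusion system $\F$ of $B$ and its family $\alpha$ of K\"ulshammer--Puig classes determine an integer $\m(\F,\alpha,d)$ for each $d\geq 0$. Robinson's ordinary weight conjecture (OWC) predicts that this integer is the number of irreducible characters of defect $d$ in $B$ \cite{Rob96,Rob04}. It is equivalent, at the level of minimal counterexamples, to Dade's projective conjecture \cite{Dad94,Eat04}. Alperin's weight conjecture (AWC) and the Alperin--McKay conjecture are among its consequences.

These conjectures have been checked for many particular groups, and there are reduction theorems due to Eaton and Robinson \cite{ER02} and to Sp\"ath \cite{Spa17}. General results include Robinson's theorem for $p$-solvable groups \cite{Rob00} and the work of An and Eaton on trivial intersection defect groups \cite{AE05}. For $D$ extraspecial of order $p^3$ and exponent $p$, Kessar, Linckelmann, Lynd and Semeraro \cite{KLLS25} computed $\m(\F,\alpha,d)$ for all nonconstrained $\F$. They deduced OWC for the principal blocks of the almost simple groups realizing these fusion systems. For the same $D$ and $p\geq 5$, An and Eaton proved the Alperin--McKay conjecture \cite{AE23}. A proof of AWC for all blocks has now been given in the preprint \cite{Ope26}. By a theorem of Robinson, this yields OWC after summation over $d$. Together with \cite{KM13} it settles the case of abelian defect groups, but it does not separate the defects when $D$ is nonabelian.

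In this paper we show that \emph{for $p\geq5$, OWC and Dade's projective conjecture hold for every block, of every finite group, whose defect groups have nilpotency class at most two} (Theorem~\ref{t:main}). The theorem is in fact more general. Let $U$ be a Sylow $p$-subgroup of $\Sp_4(p)$, a group of order $p^4$ and class three. Call a group \emph{$U$-free} if it has no section isomorphic to $U$. We prove both conjectures for $B$ under either of the following hypotheses:
\begin{enumerate}
\item[(a)] $D$ is $U$-free;
\item[(b)] every composition factor of $G$ is $U$-free.
\end{enumerate}
Hypothesis (a) covers all extraspecial defect groups and all defect groups of sectional rank two. Hypothesis (b) places no restriction on $D$. It extends the $p$-solvable theorem to all groups whose composition factors have Sylow $p$-subgroups of class at most two.

We regard the two sides of OWC as polynomials in a variable $u$, with $u^d$ recording the defect $d$. Then AWC says that they agree at $u=1$, and the McKay conjecture, proved by Cabanes and Sp\"ath \cite{CS26}, compares their leading coefficients. This suffices for a quasisimple group when only two defects occur, as happens in the $U$-free case. Under (a) or (b), however, $B$ may have arbitrarily many defects, and the main task is to pass from the components of $G$ to $G$ itself. The reduction in \cite{Spa17} asks for equivariant bijections satisfying cohomological conditions, which is more than the two counting theorems assert. We use instead a variant of the Frobenius--Mednykh formula, which expresses the local side as a count of homomorphisms from surface groups (Proposition~\ref{p:surface}). It shows that only abelian groups of outer automorphisms on two generators need to be considered, and for these the counting theorems are enough (Proposition~\ref{p:null}). Our cancellation arguments follow Kn\"orr and Robinson \cite{KR89,Rob96}, and the first steps of the induction follow \cite{ER02}.

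We do not prove OWC in general, and we obtain nothing for $p=2$ or $3$. The group $U$ marks the limit of the method, since the principal $p$-block of $\Sp_4(p)$ has characters of three different defects.

\section{Weight conjectures for blocks}

Let $\KK$ be an algebraic closure of $\mathbb{Q}_p$, with valuation ring $\OO$ and residue field $k$. We identify a block, or a sum of blocks, with its idempotent in $\OO G$ or $kG$. A \emph{triple} $(G,Z,\lambda)$ consists of a finite group $G$, a central subgroup $Z$, and $\lambda\in\Irr(Z)$. We write $Z_p$ for the Sylow $p$-subgroup of $Z$. For $Z\leq H\leq G$ and $\chi\in\Irr(H\mid\lambda)$, define $d(\chi)$ by
\[
p^{d(\chi)}=\bigl(|H:Z|/\chi(1)\bigr)_p .
\]
If $\chi$ lies over a character $\theta$ of a normal subgroup containing $Z$, then $d(\chi)\geq d(\theta)$. A twisted group algebra $\OO_\beta A$, with $\beta\in H^2(A,\KK^\times)$, is regarded in the usual way as a triple with $G/Z=A$. Its $p$-subgroups and defect groups are taken in $A$.

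For a chain $\sigma=(Q_0<\dots<Q_n)$ of $p$-subgroups, put $|\sigma|=n$ and let $G_\sigma$ be its stabilizer. We use the following cancellation principle repeatedly; see \cite{KR89,TW91}. Let $f$ be a conjugation invariant function on the subgroups of a group $X$. Then the sum of $(-1)^{|\sigma|}f(X_\sigma)$ over the $X$-classes of nonempty chains in an $X$-poset depends only on the $X$-homotopy type of the poset. It equals $f(X)$ if the poset is $X$-contractible.

Let $B$ be a sum of blocks of $G$. For $H\leq G$, let $B_H$ be the sum of the blocks of $H$ whose induced block is defined and occurs in $B$. Their defect groups are conjugate to subgroups of defect groups of blocks in $B$. By \cite[Section~3]{KR89}, every block of $G_\sigma$ induces to $G$, and $B_\sigma:=B_{G_\sigma}$ is the lift of $\Br_{Q_n}(B)$. Given a normal $p$-subgroup $Q\geq Z_p$ of $H$, let $\w(B_H,Q)$ be the sum of $u^{d(\chi)}$ over those $\chi\in\Irr(B_H\mid\lambda)$ which lie over some $\mu\in\Irr(QZ)$ with $d(\chi)=d(\mu)$. Set
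\[
\kk(B,\lambda)=\sum_{\chi\in\Irr(B\mid\lambda)}u^{d(\chi)},\qquad
\m(B,\lambda)=\sum_{\sigma}(-1)^{|\sigma|}\,\w(B_\sigma,Q_0),
\]
where $\sigma$ runs over the $G$-classes of chains of $p$-subgroups containing $Z_p$. For the sum of all blocks of $\OO_\beta A$ we write $\kk(A,\beta)$ and $\m(A,\beta)$.

For a block $B$ and $Z=1$, the polynomial $\m(B,1)$ is Robinson's original expression. It equals $\sum_d\m(\F,\alpha,d)u^d$; see \cite{Rob96,Rob04} and \cite[Section~2]{KLLS19}. For general $Z$ one retains in that formula only those characters of centric subgroups which lie over $\lambda|_{Z_p}$, and divides by the appropriate power of $u$. Only centric radical subgroups contribute. In particular, if $\Irr(B\mid\lambda)\neq\emptyset$, then $\m(B,\lambda)$ is determined by $\F$, $\alpha$ and $\lambda|_{Z_p}$.

\begin{Conj}\label{c:owc}
Let $(G,Z,\lambda)$ be a triple and $B$ a block of $G$ with defect group $D$.
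\begin{enumerate}
\item \textup{(Robinson)} $\kk(B,\lambda)=\m(B,\lambda)$.
\item \textup{(Dade)} If $Z=O_p(G)<D$, then $\sum_\sigma(-1)^{|\sigma|}\kk(B_\sigma,\lambda)=0$, where $\sigma$ runs over the $G$-classes of chains of $p$-subgroups starting at $Z$.
\end{enumerate}
\end{Conj}

We collect the deep results that we need.

\begin{Thm}\label{t:known}
The following hold.
\begin{enumerate}
\item \cite{Ope26} For every block $B$, the number of irreducible Brauer characters of $B$ is the number of conjugacy classes of $B$-weights. Consequently $\kk(B,\lambda)$ and $\m(B,\lambda)$ agree at $u=1$ when $Z_p=1$ \cite{Rob96,Rob04,KLLS19}.
\item \cite{KM13} In a block with abelian defect groups, all irreducible characters have height zero.
\item \cite{CS26,IMN07} If $(G,Z,\lambda)$ is a triple with $Z_p=1$ and $P$ is a Sylow $p$-subgroup of $G$, then $G$ and $N_G(P)$ have the same number of irreducible characters of $p'$-degree over $\lambda$.
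\item \cite{Ruh22,NS14} Let $p\geq5$, and let $E\trianglelefteq G$ be perfect with $E/Z(E)$ a direct power of $\PSL_n^\epsilon(q)$, where $p\nmid q$. Let $B$ cover a $G$-stable block of $E$ with abelian, noncentral defect group $D_1$. Then there is a subgroup $H$ with $N_G(D_1)\leq H<G$ such that $\kk(B,\lambda)=\kk(B_1,\lambda)$, where $B_1$ is the Harris--Kn\"orr correspondent of $B$ in $H$.
\end{enumerate}
\end{Thm}

Here $\PSL^+$ and $\PSL^-$ denote the linear and the unitary groups. For (4), Ruhstorfer \cite{Ruh22} proves the inductive Alperin--McKay condition in type $A$ for nondefining primes $p\geq5$. By \cite[Section~6]{NS14}, this gives a bijection between the height zero characters of the block of $E$ and those of its correspondent in $H\cap E$, with block isomorphic character triples. By (2), all characters of these two blocks have height zero, and Clifford theory gives the stated equality.

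\begin{Lem}\label{l:fong}
Let $Z\leq N\trianglelefteq G$, and let $b$ be a block of $N$ covered by the block $B$.
\begin{enumerate}
\item The Fong--Reynolds correspondent of $B$ in the stabilizer of $b$ has the same defect group as $B$ and the same polynomials $\kk$ and $\m$.
\item Suppose that $b$ is $G$-stable with defect group $Z_p$ and that $\Irr(B\mid\lambda)\neq\emptyset$. Then some block of a twisted group algebra of $G/N$ has defect group isomorphic to $D/Z_p$ and the same polynomials $\kk$ and $\m$ as $B$.
\end{enumerate}
\end{Lem}

\begin{proof}
In (1) the two blocks have isomorphic source algebras. In (2), the theorem of K\"ulshammer and Puig \cite{KP90} gives a basic Morita equivalence, linear over $\OO Z_p$, between $B$ and a block of a central extension of $G/N$ by the product of $Z_p$ and a $p'$-group. Such equivalences preserve the defects of characters, the fusion system and the K\"ulshammer--Puig classes \cite{Pui99,PZ07}.
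\end{proof}

Next let $Z\leq N\trianglelefteq G$ and $\theta\in\Irr(N\mid\lambda)$, with idempotent $e_\theta\in\KK N$. The centralizer of $N$ in $e_\theta\KK G_\theta$ is a twisted group algebra of $G_\theta/N$. Let $\A_\theta$ be the $\OO$-span of its homogeneous elements of finite order. For $N\leq H\leq G_\theta$, Clifford theory gives a bijection $\chi\mapsto\chi^*$ from $\Irr(H\mid\theta)$ to the irreducible characters of the part of $\A_\theta$ graded by $H/N$. It satisfies $d(\chi)=d(\theta)+d(\chi^*)$.

\begin{Lem}\label{l:clifford}
The formula $\pi_\theta(a)=e_\theta a$ defines a graded algebra homomorphism $(\OO G)^N\to\A_\theta$. Let $B$ be a block of $G$ with defect group $D$.
\begin{enumerate}
\item The characters over $\theta$ contribute $u^{d(\theta)}\kk(\A_\theta\pi_\theta(B))$ to $\kk(B,\lambda)$. The blocks of $\A_\theta\pi_\theta(B)$ have defect groups isomorphic to subgroups of $DN/N$.
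\item Let $\chi\in\Irr(H\mid\theta)$, and suppose that the block of $\chi^*$ induces to a block $B^*$ of $\A_\theta$. Then $\chi$ belongs to $B_H$ if and only if $B^*$ occurs in $\pi_\theta(B)$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $a\in(\OO G)^N$ be homogeneous of degree $xN$. It commutes with $e_\theta$, so $e_\theta a=0$ unless $x\in G_\theta$. In that case $e_\theta a$ is a scalar multiple of a homogeneous element of finite order. The scalar lies in $\OO$ because $a$ is integral over $\OO$. For $\chi\in\Irr(G_\theta\mid\theta)$, the central character of $\chi^G$ is that of $\chi^*$ composed with $\pi_\theta$. This gives the first assertion of (1). For the second, write $B=\Tr_{DN}^G(a)$ with $a\in(\OO G)^{DN}$. By the Mackey formula, $\pi_\theta(B)$ is a sum of relative traces from subgroups of conjugates of $DN/N$. Finally, $\pi_\theta$ commutes with restricting supports to $H$. So the central function induced from the block of $\chi$ is the central character of $B^*$ composed with $\pi_\theta$, which proves (2).
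\end{proof}

\begin{Lem}\label{l:normalp}
Let $Q\geq Z_p$ be a normal $p$-subgroup of $G$, and put $N=QZ$. Then
\[
\m(B,\lambda)=\sum_{\theta\in\Irr(N\mid\lambda)/G}u^{d(\theta)}\,\m(\A_\theta\pi_\theta(B)),
\]
and the same formula holds for $\kk$.
\end{Lem}

\begin{proof}
For $\kk$ this is Lemma~\ref{l:clifford}(1). If $Q\nleq Q_0$, then the poset of $p$-subgroups $P>Q_0$ is $N_G(Q_0)$-contractible via $P\leq PQ\geq Q_0Q$. The chains starting at $Q_0$ therefore cancel, and we may assume that $Q\leq Q_0$. Write $\w_\theta$ for the part of $\w$ coming from characters over $\theta$. The Clifford correspondence preserves defects, both in $G_\sigma$ and in $Q_0Z$, and it is compatible with block induction. Hence
\[
\m(B,\lambda)=\sum_{\theta}\ \sum_{\sigma/G_\theta}(-1)^{|\sigma|}\,\w_\theta(B_{G_\theta\cap G_\sigma},Q_0\cap G_\theta).
\]
Fix $R=Q_0\cap G_\theta$. The chains with this value of $R$ are those in the poset $\{P: P\cap G_\theta\geq R\}$ which are not in the poset $\{P: P\cap G_\theta>R\}$. The map $P\mapsto P\cap G_\theta$ retracts each of these posets, $N_{G_\theta}(R)$-equivariantly, onto its members contained in $G_\theta$. So we may restrict the inner sum to chains in $G_\theta$. By Lemma~\ref{l:clifford}(2), it is then $u^{d(\theta)}\m(\A_\theta\pi_\theta(B))$.
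\end{proof}

We end this section by showing that $\m$ satisfies the identity which Dade's conjecture predicts for $\kk$, together with a relative form of it.

\begin{Lem}\label{l:dade}
Let $B$ be a block with defect group $D$. Suppose that either
\begin{enumerate}
\item $E=G$, $R_0=Z_p$ and $D>Z_p$, or
\item $E\trianglelefteq G$, $E\cap Z_p=1$, $R_0=1$ and $D\cap E\neq1$.
\end{enumerate}
Then $\sum_\tau(-1)^{|\tau|}\m(B_\tau,\lambda)=0$, where $\tau$ runs over the $G$-classes of chains $R_0<R_1<\cdots$ of $p$-subgroups of $E$.
\end{Lem}

\begin{proof}
The sum is that of $(-1)^{|\sigma|+|\tau|}\w(B_H,Q_0)$ over the classes of pairs $(\sigma,\tau)$ with $Q_n\leq G_\tau$, where $H=G_\sigma\cap G_\tau$. Fix $\sigma$ and put $T=Q_n\cap E$. If $T>R_0$, then the poset of $Q_n$-invariant $p$-subgroups $R$ with $R_0<R\leq E$ is $G_\sigma$-contractible via $R\leq RT\geq T$. So the sum over $\tau$ vanishes. We claim that $\w(B_H,Q_0)=0$ if $T=R_0$. Suppose that some $\chi$ contributes to it.

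In case (1) we have $\sigma=(Z_p)$ and $d(\chi)=0$. Thus $\chi$ lies in a block with defect group $Z_p$ \cite{KuR87}. This is impossible for $|\tau|=0$ because $D>Z_p$, and for $|\tau|>0$ because $R_1\trianglelefteq H$.

In case (2), the group $M=H\cap E$ centralizes $Q_n$, so $Q_0\times M\trianglelefteq H$. The condition on $d(\chi)$ forces the constituents of $\chi_M$ to have defect zero. If $|\tau|>0$, this contradicts $1\neq C_{R_1}(Q_n)\trianglelefteq M$. If $|\tau|=0$, then $M=C_E(Q_n)$, and $\chi$ lies over a block $e$ of $C_G(Q_n)$ such that $(Q_n,e)$ is a $B$-Brauer pair. After conjugation, $Q_n\leq D$ and $C_D(Q_n)$ lies in a defect group of $e$. Since $C_{D\cap E}(Q_n)\neq1$, the blocks of $M$ covered by $e$ have positive defect. This is again a contradiction.
\end{proof}

\section{Weights and surface groups}

For $g\geq1$ let $\Pi_g=\langle x_1,y_1,\dots,x_g,y_g\mid\prod_i[x_i,y_i]\rangle$. Given a homomorphism $\rho$ from $\Pi_g$ to a finite group, let $K_\rho$ be its image and let $z_\rho\in H_2(K_\rho)=H_2(K_\rho,\ZZ)$ be the image of the fundamental class. Let $R_\rho$ be the normal closure in $K_\rho$ of the images of $x_2,y_2,\dots,x_g,y_g$. We call $\rho$ \emph{admissible} if $R_\rho$ is a $p$-group. For $g=1$, the class $z_\rho$ is the class $a\wedge c$ of a commuting pair. Counting $\beta$-regular conjugacy classes gives
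\begin{equation}\label{e:pairs}
\kk(A,\beta)|_{u=1}=\frac1{|A|}\sum_{ac=ca}\langle\beta,a\wedge c\rangle .
\end{equation}
The next result is modelled on the Frobenius--Mednykh formula, whose twisted form can be found in \cite{Tur07}.

\begin{Prop}\label{p:surface}
For every finite group $A$, every $\beta\in H^2(A,\KK^\times)$ and every $g\geq1$,
\[
\m(A,\beta)|_{u=p^{2g-2}}=\frac1{|A|}\sum_{\rho}\langle\beta,z_\rho\rangle ,
\]
where $\rho$ runs over the admissible homomorphisms $\Pi_g\to A$.
\end{Prop}

\begin{proof}
Write $z(X,\gamma)$ for the constant term of $\kk(X,\gamma)$. We have
\begin{equation}\label{e:KR}
z(X,\gamma)=\sum_{\tau/X}(-1)^{|\tau|}\,\kk(X_\tau,\gamma)|_{u=1},
\end{equation}
where $\tau$ runs over chains of $p$-subgroups starting at $1$. Indeed, if $\gamma$ has order prime to $p$, this is the form of AWC given in \cite{KR89}. Moreover, both sides depend only on the $p'$-part of $\gamma$. For the left side see \cite{KuR87}. On the right side, the pairs in \eqref{e:pairs} with $O_p(\langle a,c\rangle)\neq1$ cancel.

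For a chain $\sigma$ in $A$ starting at $Q$, we have $\w(A_\sigma,Q)=\sum_\mu u^{d(\mu)}z(\A_\mu)$. Here $\mu$ runs over the $A_\sigma$-orbits of irreducible $\beta$-characters of $Q$, and $\A_\mu$ is formed in $A_\sigma$. We claim that $\m(A,\beta)$ is unchanged if each $z(\A_\mu)$ is replaced by the number of all irreducible characters of $\A_\mu$. To see this, fix $Q$ and $\mu$, and let $H$ be the stabilizer of $\mu$ in $N_A(Q)$. Apply \eqref{e:KR} to each $H_\sigma/Q$. The difference in question becomes an alternating sum, over $\sigma$ and over chains $\tau$ of positive length, of a function of $H_\sigma\cap H_\tau$. Fix $\tau$, with largest member $T/Q$. The $T$-invariant $p$-subgroups $P>Q$ form an $H_\tau$-contractible poset, via $P\geq N_P(Q)\leq N_P(Q)T\geq T$. So the sum over $\sigma$ vanishes, as claimed.

By \eqref{e:pairs}, the modified term for $\sigma$ is
\begin{equation}\label{e:modified}
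\frac{|Q|}{|A_\sigma|}\sum_{(a,c)}\ \sum_{\mu}u^{d(\mu)}\zeta_\mu(a,c).
\end{equation}
Here $(a,c)$ runs over the commuting pairs in $A_\sigma/Q$, and $\mu$ over the characters fixed by $a$ and $c$. The scalar $\zeta_\mu(a,c)$ is the commutator of the corresponding homogeneous elements of $\A_\mu$. Form in $\KK_\beta Q$ the sum of the twisted commutators $[x,y]$, over all $x$ in the coset $a$ and all $y$ in the coset $c$. By the Schur relations, it acts on $\mu$ as the scalar $(|Q|/\mu(1))^2\zeta_\mu(a,c)$ if $\mu$ is fixed by $a$ and $c$, and as zero otherwise. Multiply it by $g-1$ copies of the same sum for $a=c=1$, and take the coefficient of the identity. This gives
\[
|Q|\sum_\mu\bigl(|Q|/\mu(1)\bigr)^{2g-2}\zeta_\mu(a,c)=\sum_\rho\langle\beta,z_\rho\rangle ,
\]
where $\rho$ runs over the homomorphisms with $\rho(x_1)\in a$, $\rho(y_1)\in c$ and $R_\rho\leq Q$. Thus at $u=p^{2g-2}$, the expression \eqref{e:modified} is $|A_\sigma|^{-1}\sum\langle\beta,z_\rho\rangle$, summed over all $\rho\colon\Pi_g\to A_\sigma$ with $R_\rho\leq Q$.

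Now sum over $\sigma$. The coefficient of $|A|^{-1}\langle\beta,z_\rho\rangle$ is the Euler characteristic of the poset of $K_\rho$-invariant $p$-subgroups containing $R_\rho$. This poset has a least element if $\rho$ is admissible, and it is empty otherwise.
\end{proof}

Let $K$ be a finite group and $z\in H_2(K)$. Call $(K,z)$ \emph{toral} if $K$ has a normal Sylow $p$-subgroup $P$, the quotient $K/P$ is abelian and generated by two elements, and the image of $z$ generates the cyclic group $H_2(K/P)=\Lambda^2(K/P)$. Note that for an abelian group on two generators, the generators of $\Lambda^2$ are exactly the classes $a\wedge c$ of the generating pairs.

\begin{Lem}\label{l:toral}
If $\rho$ is admissible, then $(K_\rho,z_\rho)$ is toral. If $(K,z)$ is toral, then so is its image in any quotient of $K$, and so is $(K_1,z_1)$, where $K_1\leq K$ and $z_1$ is the transfer of $z$.
\end{Lem}

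\begin{proof}
Only the last assertion needs proof. The image of $z$ in $H_2(K/P)$ is the image of the fundamental class under a surjection $\ZZ^2\to K/P$. The preimage of $K_1P/P$ is again isomorphic to $\ZZ^2$, and transfer takes the fundamental class to the fundamental class. So the transfer of $z$ to $K_1P$ maps to a generator of $H_2(K_1P/P)$. The image of $z_1$ in this $p'$-group is $|K_1P:K_1|$ times that generator, and this index is a power of $p$.
\end{proof}

\section{Blocks of quasisimple groups}

From now on $p\geq5$. The group $U$ is $C_p^3\rtimes C_p$, where $C_p$ acts with a single Jordan block. It is a quotient of $C_p\wr C_p$ and of a Sylow $p$-subgroup of $G_2(p)$. It is also involved in $\PSL_p^\epsilon(q)$ when $p\mid q-\epsilon$, since the monomial matrices there give a subgroup $C_p^{p-2}\rtimes C_p$ with a single Jordan block.

Call a quasisimple group $L$ \emph{exceptional} if $L/Z(L)\cong\PSL_n^\epsilon(q)$ with $p\mid\gcd(n,q-\epsilon)$. If $L$ is not exceptional, then $p\nmid|Z(L)|$, and $\Out(L)$ is $p$-nilpotent with cyclic Sylow $p$-subgroups \cite[Theorem~2.5.12 and Section~6.1]{GLS3}.

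\begin{Lem}\label{l:list}
Let $b$ be a block of a quasisimple group $L$ with defect group $D$. Suppose that $DZ(L)/Z(L)$ is $U$-free. Then one of the following holds.
\begin{enumerate}
\item $D$ is abelian.
\item $L/Z(L)\cong\PSL_3^\epsilon(p^f)$ and $D$ is a Sylow $p$-subgroup.
\item $L/Z(L)$ is sporadic and $D$ is a Sylow $p$-subgroup of order $p^3$.
\end{enumerate}
\end{Lem}

\begin{proof}
Put $S=L/Z(L)$. Recall that $D$ is a Sylow $p$-subgroup of the centralizer of a $p$-regular element. If $S$ is alternating, then $D$ is a direct product of Sylow $p$-subgroups of symmetric groups. So it is abelian or contains $C_p\wr C_p$.

If $S$ is of Lie type in characteristic $p$, then $D$ is trivial or a Sylow $p$-subgroup \cite[Chapter~8]{Hum06}. Unless $S$ is $\PSL_2(p^f)$ or $\PSL_3^\epsilon(p^f)$, it involves $\operatorname{PSp}_4(p)$ or $G_2(p)$.

If $S$ is sporadic, then the character tables \cite{Atlas} show that for $p\geq 5$, a block which is not of maximal defect has defect at most $2$. Sylow subgroups of order at least $p^4$ occur only for $p=5$ in $Co_1$, $Ly$, $HN$, the Baby Monster and the Monster, and for $p=7$ in the Monster. For $Co_1$ this Sylow subgroup is $U$. In the other cases it contains a Sylow $p$-subgroup of $G_2(p)$.

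Finally, let $S$ be of Lie type in characteristic different from $p$. By \cite[Theorem~4.10.2]{GLS3} and the order formulas, any such simple group with nonabelian Sylow $p$-subgroups involves some $\PSL_p^\epsilon(q')$ with $p\mid q'-\epsilon$, and hence involves $U$. For a classical group over $\mathbb F_q$, this section comes from a subgroup of type $\GL_p^\epsilon(q^j)$. Otherwise either $p=5$ and the type is $E_6$, ${}^2E_6$, $E_7$ or $E_8$, or $p=7$ and the type is $E_7$ or $E_8$. The section then comes from a subsystem subgroup of type $A_{p-1}^\epsilon(q)$ or ${}^2A_4(q^2)$.

We may assume that $S=\mathbf G^F/Z(\mathbf G^F)$ with $\mathbf G$ simple and simply connected. Then $D$ is a quotient, by a central subgroup of $\mathbf G^F$, of a Sylow $p$-subgroup $\hat D$ of $\mathbf C^F$. Here $\mathbf C$ is the centralizer of a $p$-regular element, with Jordan decomposition $sv$. Put $\mathbf C_1=Z(C_{\mathbf G}(s))\,\mathbf C^\circ$. The index $|\mathbf C:\mathbf C_1|$ is the order of the component group of the centralizer of $v$ in the adjoint group of $C_{\mathbf G}(s)$. By \cite{LS12} it is prime to $p$, unless $p=5$, $s=1$ and $v$ has type $E_8(a_7)$, in which case $|\hat D|\leq5$. Modulo its unipotent radical, $\mathbf C_1$ is a central product of a diagonalizable group and a semisimple group. Let $\mathbf H$ be the simply connected cover of the latter. The nonabelian composition factors of $\mathbf H^F$ are $U$-free, so by the previous paragraph they have abelian Sylow $p$-subgroups. In particular none of them is exceptional, and $p\nmid|Z(\mathbf H)^F|$. By Lang's theorem, $\hat D$ is therefore a central product of a Sylow $p$-subgroup of $\mathbf H^F$ with an abelian group. Thus $\hat D$ is abelian.
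\end{proof}

In cases (2) and (3), a Sylow $p$-subgroup of $L/Z(L)$ contains its centralizer; see \cite[Section~2.6]{GLS3} and \cite{Atlas}. So $b$ is the only block of maximal defect over its character of $Z(L)$. In case (2), an automorphism of $L$ which centralizes $D$ is inner.

\begin{Lem}\label{l:defects}
In Lemma~\ref{l:list}, suppose that $p\nmid|Z(L)|$ and $|D|=p^e>1$. There is a poset $\mathcal P$ of nontrivial $p$-subgroups of $L$, equivalent under $\Aut(L)$ to the poset of all of them, with the following property. Let $\tau$ be a chain in $\mathcal P\cup\{1\}$ starting at $1$. Then every character in $b_\tau$ has defect $e$ in case \textup{(1)}, and defect $e$ or $2e/3$ in cases \textup{(2)} and \textup{(3)}.
\end{Lem}

\begin{proof}
In cases (1) and (3), take the elementary abelian subgroups. Let $c$ be a block in $b_\tau$ with defect group $R$. Then $R$ contains the members of $\tau$, so $C_L(R)\leq L_\tau$. Hence a maximal $c$-Brauer pair is a self-centralizing $b$-Brauer pair, and after conjugation $C_D(R)\leq R\leq D$. In case (1) this gives $R=D$, and Theorem~\ref{t:known}(2) applies. In case (3) it gives $|R|\geq p^2$. By Brauer's theory of blocks of defect one, $c$ then has no character of defect at most $1$.

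In case (2), take the unipotent radicals of the proper parabolic subgroups, and put $q=p^f$. The characters of $L$ other than the Steinberg character have degrees with $p$-part $1$ or $q$ \cite{SF73}. The same holds for a Borel subgroup, whose normal Sylow $p$-subgroup has character degrees $1$ and $q$. For $\epsilon=+$ there remain the maximal parabolic subgroups. Their characters are either inflated from a Levi factor of type $A_1$, or lie over a nontrivial character of the radical $C_p^{2f}$. Such a character of the radical extends to its inertia group. This has $p'$-index, and modulo the radical it has a normal abelian Sylow $p$-subgroup. So the characters of the second kind have $p'$-degree.
\end{proof}

\section{Clifford classes}

Let $Z\leq N\trianglelefteq G$, let $\bar G=G/N$, and let $b$ be a $G$-stable block of $N$. Fix a $G$-invariant set of chains of $p$-subgroups of $N$ starting at $1$. Let $\Omega$ be the set of $N$-orbits of pairs $(\tau,\theta)$, where $\tau$ is one of these chains and $\theta\in\Irr(b_\tau\mid\lambda)$. For the orbit $\omega$ of $(\tau,\theta)$, put $|\omega|=|\tau|$ and $d(\omega)=d(\theta)$. Let $\A_\omega$ be the algebra $\A_\theta$ formed for $N_\tau\trianglelefteq G_\tau$. It is a twisted group algebra of the stabilizer $\bar G_\omega$.

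To keep track of blocks we use Dade's theory of block extensions \cite{Dad73}. The algebra $\C=(kGb)^N$ is graded by $\bar G$, and $\C_1$ is local. Let $I\trianglelefteq\bar G$ be the group of degrees in which $\C$ has a homogeneous unit. It consists of the cosets which act on $kNb$ by inner automorphisms. The quotient of $\C$ by the span of its homogeneous nonunits is a twisted group algebra $k_\gamma I$.

Let $R$ be the largest member of $\tau$. Following $\Br_R$ by $\pi_\theta$ gives a unital graded homomorphism $\pi_\omega\colon\C\to k\otimes\A_\omega$, equivariant for $\bar G_\omega$. It kills the homogeneous nonunits, since they are nilpotent. So $I$ fixes every $\omega$, and $\pi_\omega$ identifies $k_\gamma I$ with the part of $k\otimes\A_\omega$ graded by $I$. Applying $\Br$ at a defect group of $b$ shows in the same way that each element of $I$ has a representative centralizing that defect group.

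Put $I_0=O_{p'}(I)$ and $A=\bar G/I_0$, and let $\hat N$ be the preimage of $I_0$ in $G$. As $I_0$ is a $p'$-group, the blocks of $\hat N$ covering $b$ correspond to the matrix factors of $k_\gamma I_0$. Let $\eta$ be such a block, and suppose that it is $G$-stable. Then $\A_\omega\pi_\omega(\eta)$ is a matrix algebra of $p'$-degree over a twisted group algebra $\OO_{\beta_\omega}A_\omega$. Regard $\eta$ as a sum of blocks of $G$. Lemma~\ref{l:clifford}(1) gives
\begin{equation}\label{e:expand}
\sum_{\tau/G}(-1)^{|\tau|}\kk(\eta_\tau,\lambda)=\sum_{\omega\in\Omega/A}(-1)^{|\omega|}u^{d(\omega)}\,\kk(A_\omega,\beta_\omega).
\end{equation}
The term for $\omega=(\tau,\theta)$ accounts for the characters lying over $\theta$. By the same lemma, each defect group of a block of $\OO_{\beta_\omega}A_\omega$ is a section of $D/Z_p$, for a defect group $D$ of some block in $\eta$. If $I$ is $p$-nilpotent, then $\eta$ is a single block of $G$. Indeed, it is then covered by a unique block of the preimage of $I$, and that block is covered by a unique block of $G$ \cite{Dad73}, \cite[Section~3]{Mur13}.

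For $\omega,\omega'\in\Omega$ let $\beta(\omega,\omega')=\beta_\omega\beta_{\omega'}^{-1}$, a class on $A_\omega\cap A_{\omega'}$. It can be described without reference to $\eta$. Take the difference of the two central extensions of $\bar G_\omega\cap\bar G_{\omega'}$ given by $\A_\omega$ and $\A_{\omega'}$. The pair $(\pi_\omega,\pi_{\omega'})$ splits it over $I_0$ modulo $p$, and this splitting lifts uniquely. The quotient by the splitting is $\beta(\omega,\omega')$, because the matrix factor that is removed is the same for $\omega$ and $\omega'$.

This description involves only automorphisms of $N$. Let $x\in G$ fix $\omega$, and choose $n\in N$ such that $nx$ fixes $(\tau,\theta)$. The component of $\A_\omega$ of degree $xN$ is spanned by $M^{-1}nx$, where $M\in e_\theta\KK N_\tau$ is an \emph{intertwiner}: conjugation by $M$ and by $nx$ agree on $e_\theta\KK N_\tau$. Similarly, a homogeneous unit of $\C$ has the form $c^{-1}x$, where $c$ is a unit of $kNb$ inducing $x$. The factor $x$ cancels in the difference of the two extensions.

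In particular, let $b$ be a block of a quasisimple group $L$ with $p\nmid|Z(L)|$. Let $\Omega(L,b)$ be formed from all chains starting at $1$. Let $I(L,b)\leq\Out(L)_b$ consist of the classes which are inner on $kLb$, and put
\[
A(L,b)=\Out(L)_b/O_{p'}(I(L,b)).
\]
Then $A(L,b)$ acts on $\Omega(L,b)$, and the recipe above defines $\beta(\omega,\omega')$ on the common stabilizer of $\omega$ and $\omega'$ in $A(L,b)$.

\begin{Prop}\label{p:null}
Let $L$ be a nonexceptional quasisimple group, and let $b$ be a block of $L$ with nontrivial $U$-free defect groups. Let $(K,z)$ be toral, with $K\leq A(L,b)$, and suppose that $K$ fixes $\omega_0\in\Omega(L,b)$. Then for every $d$,
\[
F_d(K,z):=\sum_{\substack{\omega\in\Omega(L,b)^K\\ d(\omega)=d}}(-1)^{|\omega|}\langle\beta(\omega,\omega_0),z\rangle=0 .
\]
\end{Prop}

\begin{proof}
Since $A(L,b)$ is $p$-nilpotent with cyclic Sylow $p$-subgroups, we have $K=P\times K_0$ with $P$ a cyclic $p$-group and $K_0$ an abelian $p'$-group on two generators. Thus $z$ generates the $p'$-group $H_2(K)=\Lambda^2K_0$. We may assume that the character of $Z(L)$ under $b$ is faithful. Put $I_0=O_{p'}(I(L,b))$, and let $\tilde K\leq\Out(L)_b$ be the preimage of $K$.

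We first realize $K$ in a finite group. Write $\omega_0=(\tau_0,\theta_0)$. Let $Y$ be the group of pairs $(y,M)$, where $y\in\Aut(L)$ fixes $(\tau_0,\theta_0)$ and has its class in $\tilde K$, and $M$ is an intertwiner for $y$. Then $L_{\tau_0}$ is a normal subgroup of $Y$, and the quotient is a central extension of $\tilde K$ by $\KK^\times$. The Schur multiplier of $\tilde K$ is a $p'$-group. So $Y$ has a finite subgroup $Y_0\geq L_{\tau_0}$ which maps onto $\tilde K$ and meets the scalars in a $p'$-group $Z$. Let $X$ be the quotient of $L\rtimes Y_0$ which identifies the two copies of $L_{\tau_0}$, and let $\lambda$ be the inclusion of $Z$ in $\KK^\times$. Then $X/LZ=\tilde K$, and $\theta_0$ extends to its stabilizer $Y_0$. Hence $\A_{\omega_0}$ is the group algebra of $\tilde K$. Let $\eta$ correspond to the trivial character of $I_0$. Then $\eta$ is $X$-stable, and $\beta_\omega=\beta(\omega,\omega_0)$.

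For $K'\leq K$ and $\xi\in H^2(K,\KK^\times)$, form a group $X'$ as follows. Take the preimage of $K'$ in $X$, and pull back to it a central $p'$-extension of $K'$ representing $\xi$. This replaces $\beta_\omega$ by $\xi\beta_\omega$. Let $S_d(K',\xi)$ be the alternating sum, over the $X'$-classes of chains $\tau$ in $L$, of the number of characters in $\eta_\tau$ which lie over characters of $L_\tau$ of defect $d$. By \eqref{e:expand} and \eqref{e:pairs},
\begin{equation}\label{e:Sd}
S_d(K',\xi)=\frac1{|K'|}\sum_{a,c\in K'}\langle\xi,a\wedge c\rangle\,F_d(\langle a,c\rangle,a\wedge c).
\end{equation}
Suppose that this vanishes for all $K'$ and $\xi$. By M\"obius inversion over $K'$, the corresponding sum over the generating pairs of $K$ vanishes. The classes $\xi$ are all the characters of $\Lambda^2K$, so $F_d(K,a\wedge c)=0$ for each generating pair. In particular $F_d(K,z)=0$. The same argument applies to a sum over several values of $d$.

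By Theorem~\ref{t:known}(1) and Lemma~\ref{l:dade}(2), we have $\sum_dS_d(K',\xi)=0$. Hence
\begin{equation}\label{e:total}
\sum_dF_d(K,z)=0 .
\end{equation}
Each term of $S_d(K',\xi)$ is a function of the stabilizer $X'_\tau$, so this sum may be computed in the poset of Lemma~\ref{l:defects}. Thus $F_d(K,z)=0$ for every defect $d$ not listed in that lemma. In case (1) of Lemma~\ref{l:list}, the proposition now follows from \eqref{e:total}. In cases (2) and (3) it suffices to show that $F_e(K,z)=0$, where $p^e=|L|_p$.

In case (2) we have $I(L,b)=1$, and in case (3) we have $|\Out(L)|\leq2$. So either $I_0=1$ or $K=1$. If $K=1$, we replace $X$ by $L$ in what follows. Then in either case $\eta$ is the sum of all blocks over $b$ and $\lambda$. Take $K'=P\times K_0'$ with $K_0'\leq K_0$, and let $T$ be a Sylow $p$-subgroup of $X'$. Consider the alternating sum, over $\tau$, of the number of characters of $X'_\tau$ over the given central character which have defect $\log_p|T|$. All of these characters lie in $\eta_\tau$, since $b$ is the only block of maximal defect over its central character. They are exactly the characters which lie over some $\omega$ with $d(\omega)=e$ that is fixed by $P$. So the alternating sum is
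\[
\frac{|P|}{|K_0'|}\sum_{a,c\in K_0'}\langle\xi,a\wedge c\rangle\,F_e(P\langle a,c\rangle,a\wedge c).
\]
On the other hand, apply Theorem~\ref{t:known}(3) to each $X'_\tau$ containing $T$. The sum becomes an alternating sum, over the $N_{X'}(T)$-classes of $T$-invariant chains $\tau$, of a function of the stabilizer of $\tau$ in $N_{X'}(T)$. The nontrivial $T$-invariant $p$-subgroups $R$ of $L$ form an $N_{X'}(T)$-contractible poset, via $R\leq R(T\cap L)\geq T\cap L$. So the sum vanishes. Inverting over $K_0'$ and $\xi$ as before gives $F_e(K,z)=0$.
\end{proof}

We now pass to products. Suppose that $N=EZ$, where $E=L_1\cdots L_n$ is a central product of nonexceptional quasisimple groups permuted by $G$, and $Z(E)\leq Z$. Suppose also that $\Irr(b\mid\lambda)\neq\emptyset$, and that the block $b_i$ of $L_i$ under $b$ has nontrivial $U$-free defect groups for each $i$. To form $\Omega$ we use the chains of \emph{product subgroups} $R_1\cdots R_n$, where $R_i$ is a $p$-subgroup of $L_i$. Sending a $p$-subgroup of $E$ to the product of its projections shows that the nontrivial product subgroups form a poset $G$-homotopy equivalent to that of all nontrivial $p$-subgroups of $E$.

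Each $b_i$ has at least two irreducible characters, and $I$ fixes every character in $\Irr(b\mid\lambda)$. So $I$ normalizes each $L_i$. An automorphism of $kNb=kZ_p\otimes\bigotimes_ikL_ib_i$ which preserves the factors is inner only if it is inner on each factor, by the Krull--Schmidt theorem for bimodules. Hence $I$ maps to $I(L_i,b_i)$ for each $i$, and the stabilizer of $L_i$ in $A$ maps to $A(L_i,b_i)$.

\begin{Prop}\label{p:product}
In this situation, let $n\geq1$ and let $(K,z)$ be toral with $K\leq A$. Then
\[
\sum_{\omega\in\Omega^K}(-1)^{|\omega|}u^{d(\omega)}\langle\beta_\omega,z\rangle=0 .
\]
\end{Prop}

\begin{proof}
We may assume that $K$ fixes some $\omega'\in\Omega$, and we divide the sum by $\langle\beta_{\omega'},z\rangle$. Let $j$ run over representatives for the orbits of $K$ on $\{1,\dots,n\}$. Let $K_j$ be the stabilizer of $j$, and put $n_j=|K:K_j|$. Let $(\bar K_j,z_j)$ be the image in $A(L_j,b_j)$ of $K_j$ together with the transfer of $z$. This pair is toral by Lemma~\ref{l:toral}.

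An element $\omega\in\Omega$ amounts to elements $\omega_i\in\Omega(L_i,b_i)$, together with a rule for interleaving the steps of the $n$ chains, in which simultaneous steps are allowed. It is fixed by $K$ exactly when $K$ permutes the $\omega_i$ and the chains in each orbit take their steps simultaneously. The $\omega_i$ are then determined by the $\omega_j$, which are arbitrary $\bar K_j$-fixed elements, and $d(\omega)=\sum_jn_jd(\omega_j)$. For given $\omega_j$, the possible rules index the cells in the standard subdivision of a product of open simplices of dimensions $|\omega_j|$. So the signs $(-1)^{|\omega|}$ add up to $\prod_j(-1)^{|\omega_j|}$.

An intertwiner for $x\in G$ is a tensor product of intertwiners for the isomorphisms $L_i\to L_{x(i)}$ induced by $x$. If $xN\in I_0$, then a unit of $kNb$ inducing $x$ can be chosen as a product of units of the algebras $kL_ib_i$. The Brauer homomorphism at a product subgroup respects these decompositions. Thus, in the central extension of $K$ defining $\beta(\omega,\omega')$, the line over $x$ is the tensor product over $i$ of the lines attached to the maps $L_i\to L_{x(i)}$. This is the usual description of corestriction, so
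\[
\beta(\omega,\omega')|_K=\prod_j\cor_{K_j}^K\beta(\omega_j,\omega_j'),\qquad
\langle\beta(\omega,\omega'),z\rangle=\prod_j\langle\beta(\omega_j,\omega'_j),z_j\rangle .
\]
The sum in question is therefore $\prod_j\sum_du^{n_jd}F_d(\bar K_j,z_j)$. Each factor is zero by Proposition~\ref{p:null}.
\end{proof}

\section{Verification of the conjectures}

\begin{Thm}\label{t:main}
Let $p\geq5$, let $(G,Z,\lambda)$ be a triple, and let $B$ be a $p$-block of $G$ with defect group $D$. Suppose that either
\begin{enumerate}
\item[(a)] $D/Z_p$ is $U$-free, or
\item[(b)] every composition factor of $G$ is $U$-free.
\end{enumerate}
Then both parts of Conjecture~\ref{c:owc} hold for $B$. In particular, they hold whenever $D$ has nilpotency class at most two.
\end{Thm}

\begin{proof}
Hypothesis (a) passes to any block whose defect group modulo the centre is a section of $D/Z_p$. Hypothesis (b) passes to central extensions of sections of $G$. So one of them holds for each block considered below. In particular one of them holds for the blocks in $B_\sigma$, and part (2) of the conjecture follows from part (1) by Lemma~\ref{l:dade}(1).

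Take a counterexample to part (1) with $|G:Z|$ minimal. Then $\Irr(B\mid\lambda)\neq\emptyset$ and $G\neq Z$. By Lemma~\ref{l:fong}(1), every block of a normal subgroup covered by $B$ is $G$-stable. By Lemmas~\ref{l:normalp} and~\ref{l:clifford}(1), we have $O_p(G)\leq Z$. By Lemma~\ref{l:fong}(2), $B$ covers no block with defect group $Z_p$ of a normal subgroup properly containing $Z$. It follows that $F(G)=Z$. It also follows that for each component $L$ of $G$, the block of $L$ under $B$ has noncentral defect group $D\cap L$. Let $E=L_1\cdots L_n$ be the product of the components, and put $N=EZ=F^*(G)$. Then $n\geq1$ and $C_G(E)=Z$. Under either hypothesis, Lemma~\ref{l:list} applies to each component.

Suppose that some component is exceptional, and let $E_1$ be the product of its conjugates. By Lemma~\ref{l:list}, the group $D_1=D\cap E_1$ is abelian. Let $H<G$ and $B_1$ be as in Theorem~\ref{t:known}(4), so that $\kk(B,\lambda)=\kk(B_1,\lambda)$. The subgroup $D_1$ is abelian and strongly closed in the fusion system $\F$ of $B$. Hence it is normal in $\F$, and every centric radical subgroup $Q$ contains it. For such $Q$ we have $N_G(Q)\leq N_G(D_1)\leq H$. So $B$ and $B_1$ have the same fusion system and the same K\"ulshammer--Puig classes at centric radical subgroups. Thus $\m(B,\lambda)=\m(B_1,\lambda)$, contrary to minimality.

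So no component is exceptional, and we are in the situation of Proposition~\ref{p:product}, with $b$ the block of $N$ under $B$. The group $I$ embeds in $\prod_i\Out(L_i)$, so it is $p$-nilpotent. Hence $B=\eta$, where $\eta$ is the $G$-stable block of $\hat N$ covered by $B$. Since $|A_\omega|<|G:Z|$, minimality gives $\kk(A_\omega,\beta_\omega)=\m(A_\omega,\beta_\omega)$ for every $\omega\in\Omega$. Set $u=p^{2g-2}$ in \eqref{e:expand} and apply Proposition~\ref{p:surface}. We obtain
\[
\sum_{\tau/G}(-1)^{|\tau|}\kk(B_\tau,\lambda)
=\frac1{|A|}\sum_{\rho}\ \sum_{\omega\in\Omega^{K_\rho}}(-1)^{|\omega|}u^{d(\omega)}\langle\beta_\omega,z_\rho\rangle ,
\]
where $\rho$ runs over the admissible homomorphisms $\Pi_g\to A$. Each inner sum is zero, by Lemma~\ref{l:toral} and Proposition~\ref{p:product}. As this holds for all $g\geq1$, the left side vanishes as a polynomial in $u$.

By the cancellation principle, the same is true when $\tau$ runs over all chains of $p$-subgroups of $E$ starting at $1$. By Lemma~\ref{l:dade}(2), the corresponding alternating sum of the $\m(B_\tau,\lambda)$ also vanishes. If $|\tau|>0$, then $G_\tau<G$ because $O_p(E)=1$, and so $\kk(B_\tau,\lambda)=\m(B_\tau,\lambda)$ by minimality. Comparing the two sums leaves $\kk(B,\lambda)=\m(B,\lambda)$. This contradiction completes the proof.
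\end{proof}

We close by returning to the questions of \cite{KLLS25}.

\begin{Cor}
Let $p\geq5$, and let $B$ be a block with $U$-free defect group $D$, fusion system $\F$ and K\"ulshammer--Puig classes $\alpha$.
\begin{enumerate}
\item For every $d$, the number of irreducible characters of defect $d$ in $B$ is $\m(\F,\alpha,d)$. In particular $\m(\F,\alpha,d)\geq0$.
\item The block $B$ has as many characters of height zero as its Brauer correspondent, and this number is at most $|D:[D,D]|$.
\item If $D$ is extraspecial of order $p^3$ and exponent $p$ and $\F$ is nonconstrained, then the numbers of characters of $B$ of defects $2$ and $3$ are those listed for $\F$ in \cite[Table~3]{KLLS25}.
\end{enumerate}
\end{Cor}

\begin{proof}
Part (1) is Theorem~\ref{t:main} with $Z=1$. If $|D|=p^e$, then $\m(\F,\alpha,e)$ depends only on $\Aut_\F(D)$ and $\alpha_D$. So (2) follows from (1), applied to $B$ and to its Brauer correspondent, together with \cite[Proposition~2.2]{KLLS25}. In (3), the family $\alpha$ is trivial by \cite[Theorem~4.4]{KLLS25}, and (1) applies.
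\end{proof}

\end{document}
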